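# Ramanujan's series for 1/π: supercongruences at ordinary and supersingular primes, and a converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Van Hamme–Zudilin supercongruences modulo $p^3$ for every Ramanujan series for $1/\pi$ attached to a CM point, in the four hypergeometric and the six sporadic Apéry-like families. The best general result so far covered only primes that split in the CM field. We obtain the stronger congruences modulo $(pN)^3$ conjectured by Z.-W. Sun, and hence the Dwork-type congruences modulo $p^{3r}$. We also prove a converse: the congruence modulo $p$ alone, on a set of primes of density one, forces complex multiplication and therefore the formula for $1/\pi$.

## 1. Introduction

Ramanujan's series, such as
$$\sum_{n\ge0}\frac{(4n)!}{n!^4}\,\frac{1103+26390n}{396^{4n}}=\frac{9801}{2\sqrt2\,\pi},$$
have conjectural arithmetic counterparts. Van Hamme [VH] and Zudilin [Z] observed that the sum of the first $p$ terms is $\pm p$ times the first term modulo $p^3$. Z.-W. Sun uses congruences in the opposite direction, to discover new series. Van Hoeij, Tsai and Ye [HTY] showed that two classes of his series come from complex multiplication (CM).

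This raises two questions. Why does CM produce supercongruences? Why do congruences detect series for $1/\pi$? We answer both for the classical families.

### The series

Let $u_0=1$ and
$$(n+1)^3u_{n+1}=(2n+1)(\alpha n^2+\alpha n+\beta)u_n-\gamma n^3u_{n-1}.$$
Put
$$F(t)=\sum_{n\ge0}u_nt^n,\qquad F_N(t)=\sum_{n<N}u_nt^n,\qquad R(t)=1-2\alpha t+\gamma t^2.$$

In the four *hypergeometric* cases, $F={}_3F_2(\frac12,s,1-s;1,1;2\alpha t)$. The last two columns are used in §2.

| $s$ | $(\alpha,\beta,\gamma)$ | $u_n$ | curve $E$ | $e$ |
|---|---|---|---|---|
| 1/2 | $(32,8,0)$ | $(2n)!^3/n!^6$ | $y^2=X(X+1)(X+x)$ | 2 |
| 1/3 | $(54,12,0)$ | $(2n)!(3n)!/n!^5$ | $y^2=4X^3+(X+x/27)^2$ | 3 |
| 1/4 | $(128,24,0)$ | $(4n)!/n!^4$ | $y^2=X(X^2+X+x/4)$ | 2 |
| 1/6 | $(864,120,0)$ | $(6n)!/((3n)!\,n!^3)$ | $y^2=4X^3+X^2-x/108$ | 1 |

The six *sporadic* cases are as follows. Here $\eta_k=\eta(k\tau)$, and "$+k$" adjoins an Atkin–Lehner involution.

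| $(\alpha,\beta,\gamma)$ | $\Gamma$ | $t$ | $\Theta$ |
|---|---|---|---|
| $(-11,-5,125)$ | $\Gamma_0(5)$ | $(\eta_5/\eta_1)^6$ | $\eta_1^5/\eta_5$ |
| $(17,5,1)$, Apéry | $\Gamma_0(6)+6$ | $(\eta_1\eta_6/\eta_2\eta_3)^{12}$ | $(\eta_2\eta_3)^7/(\eta_1\eta_6)^5$ |
| $(-10,-4,64)$, Domb | $\Gamma_0(6)+3$ | $(\eta_2\eta_6/\eta_1\eta_3)^6$ | $(\eta_1\eta_3)^4/(\eta_2\eta_6)^2$ |
| $(-7,-3,81)$ | $\Gamma_0(6)+2$ | $(\eta_3\eta_6/\eta_1\eta_2)^4$ | $(\eta_1\eta_2)^3/(\eta_3\eta_6)$ |
| $(12,4,16)$ | $\Gamma_0(8)+8$ | $(\eta_1\eta_8/\eta_2\eta_4)^8$ | $(\eta_2\eta_4)^6/(\eta_1\eta_8)^4$ |
| $(9,3,-27)$ | $\Gamma_0(9)+9$ | $(\eta_1\eta_9/\eta_3^2)^6$ | $\eta_3^{10}/(\eta_1\eta_9)^3$ |

In all ten cases $F(t(\tau))=\Theta(\tau)$ for a Hauptmodul $t$ and a form $\Theta$ of weight 2. For $s=1/6$ this means $t=1/j$ and $\Theta=\sqrt{E_4}$.

**Definition.** A triple $(t_0,a,b)$ of algebraic numbers is a *Ramanujan triple* if $bR(t_0)\ne0$, $t_0=t(\tau_0)$ for an imaginary quadratic $\tau_0$, and
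$$a+b\,\frac{t(\tau_0)}{t'(\tau_0)}\left(\frac{\Theta'(\tau_0)}{\Theta(\tau_0)}+\frac2{\tau_0-\bar\tau_0}\right)=0.\tag{1}$$

This is the standard construction of series for $1/\pi$ [B, CC, CG]. Condition (1) does not depend on the choice of $\tau_0$ above $t_0$. If the series converges, then for a suitable choice
$$\sum_{n\ge0}(a+bn)u_nt_0^n=\frac c\pi,\qquad c=\frac{b}{2\,\mathrm{Im}\,\tau_0\,\sqrt{R(t_0)}}.\tag{2}$$
Divergent series are allowed below. Write $\mathbb Q(\tau_0)=\mathbb Q(\sqrt{-D})$ and put
$$S_N=\sum_{n<N}(a+bn)u_nt_0^n,\qquad \kappa=\frac b{\sqrt{-D\,R(t_0)}}.$$
Thus $\kappa$ is a rational multiple of $ic$.

### Previous results

- Individual series have been treated by hypergeometric identities and the WZ method; see [Z, Sw, OZ]. Guo and Zudilin [GZ] obtained congruences modulo $p^{3r}$ for some of them.
- Chisholm, Deines, Long, Nebe and Swisher [CDLNS] proved a general congruence modulo $p^2$ for hypergeometric CM series.
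- Beukers [B] proved a general congruence for $S_p$ modulo $p^3$ at primes that **split** in $\mathbb Q(\sqrt{-D})$, under some further conditions. He explicitly leaves the inert primes open.

Swisher [Sw] conjectured extensions to $S_{p^r}$. Sun [S1, S2] conjectured extensions to $S_{pN}$, and Guillera [G] conjectured extensions to irrational $t_0$. Sun [S2, Conjecture 1.1] also conjectured that congruences modulo $p^2$ characterize rational series for $1/\pi$.

### New results

Put $m_N=N^3u_N$ in the hypergeometric cases and $m_N=N^3$ in the sporadic cases. Throughout, $p\ge5$ is prime, and $p\neq5$ for the family of level 5.

**Theorem A.** *Let $(t_0,a,b)$ be a Ramanujan triple. Fix an embedding $\bar{\mathbb Q}\subset\bar{\mathbb Q}_p$, and let $\sigma\in\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ induce the $p$-th power map on the residue field. Assume that $t_0,a,b$ lie in an unramified extension of $\mathbb Q_p$, that $t_0$ is a unit, and that $a$ and $b^2/R(t_0)$ are integral. Then for every $N\ge1$,*
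$$S_{pN}\equiv p\,\frac{\kappa}{\sigma(\kappa)}\,\sigma(S_N)\pmod{p^3m_N}.$$

The hypotheses exclude only finitely many primes. The prime $p$ may be split, inert or ramified in the CM field.

Suppose that the triple is rational, that $c\in\mathbb Q\sqrt d$ with $d$ a squarefree integer, and that $p\nmid d$. Then Theorem A reads
$$S_{pN}\equiv\Big(\frac{-d}p\Big)p\,S_N\pmod{p^3m_N}.\tag{3}$$
The case $N=1$ is the Van Hamme–Zudilin conjecture. The case $N=p^{r-1}$ gives the modulus $p^{3r}$.

For the 36 known convergent rational hypergeometric series (see [CG]), inspection shows that the numerator of $R(t_0)$ divides $b^2$ up to powers of 2 and 3, when $a,b$ are coprime integers. So (3) holds for all 36, at every $p\nmid 6d$ for which $t_0$ is a unit. For example, the Chudnovsky series satisfies
$$\sum_{n<p}\frac{(6n)!}{(3n)!\,n!^3}\,\frac{13591409+545140134n}{(-640320)^{3n}}\equiv13591409\Big(\frac{-10005}p\Big)p\pmod{p^3}$$
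for all $p\nmid640320$. The Domb triple $(-1/64,1,5)$ gives Sun's congruence modulo $(pN)^3$ from [S1, Conjecture 77] for all $p\ge5$.

**Theorem B.** *Let $t_0,a,b$ lie in a number field $K\subset\mathbb C$, with $t_0R(t_0)\ne0$ and $(a,b)\ne(0,0)$. Suppose that, for all $p$ outside a set of natural density zero, $S_p\equiv0$ modulo every prime of $K$ above $p$. Then $(t_0,a,b)$ is a Ramanujan triple. In particular Theorem A applies, and the series, if convergent, is a nonzero algebraic multiple of $1/\pi$.*

Thus, for these families, three properties are equivalent: being a Ramanujan triple, satisfying the congruence modulo almost all $p$, and satisfying the full supercongruences at almost all $p$.

We do not treat $p=3$, series for $1/\pi^2$, or the two-parameter sequences of [HTY]. We also do not settle the transcendence question of whether a non-CM series could accidentally sum to an algebraic multiple of $1/\pi$.

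**Method.** We first prove a power series congruence for the Frobenius lift $q\mapsto q^p$. This lift does not extend to supersingular points. We therefore restate the congruence in terms of the crystalline Verschiebung, which does extend. A Ramanujan series corresponds to the product of the two CM eigenvectors in de Rham cohomology; these eigenvectors also underlie [CDLNS]. At a supersingular prime the Verschiebung can swap the two eigenlines, but it still preserves their product.

## 2. The geometric setting

Let $q=e^{2\pi i\tau}$, $\theta=t\,d/dt$, $\theta_q=q\,d/dq$, and
$$L=\theta^3-t(2\theta+1)(\alpha\theta^2+\alpha\theta+\beta)+\gamma t^2(\theta+1)^3.$$
The recurrence gives
$$LF_N=-N^3u_Nt^N+\gamma N^3u_{N-1}t^{N+1}\in m_N\mathbb Z[t].\tag{4}$$

We use the following classical facts [B, BBG, CC, Co, K].

**(F1)** We have $t\in q+q^2\mathbb Z[[q]]$ and $\Theta=F(t)\in1+q\mathbb Z[[q]]$. The operator $L$ kills $F$, $F\log q$ and $F\log^2q$. The function $w=\theta_qt/(t\Theta)$ satisfies $w^2=R(t)$.

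**(F2)** Over $\mathbb Z[1/6]$ (over $\mathbb Z[1/30]$ in level 5) there is a smooth affine curve $Y$ with geometrically connected fibres. It carries an elliptic curve $E$, a unit $t$, a generator $\Omega$ of the square of the Hodge bundle, and a nowhere vanishing vector field $\partial$. There is a $q$-expansion map under which $E$ becomes the Tate curve $\mathbb G_m/q^{e\mathbb Z}$ and
$$t\mapsto t(q),\qquad\Omega\mapsto\Theta\,\omega_{\rm can}^2,\qquad\partial\mapsto\Theta^{-1}\theta_q.$$

In the hypergeometric cases, $Y$ is the affine $x$-line with $0$ and $1$ removed, $E$ is given in the first table, and
$$t=2x(1-x)/\alpha,\qquad\Omega=(dX/y)^2,\qquad\partial=x(1-x)\,d/dx.$$
Here (F2) is Clausen's formula $F(t)={}_2F_1(s,1-s;1;x)^2$ together with the inversion formulas of Jacobi and Ramanujan.

In a sporadic case of level $\nu$, take $e=1$ and let $Y$ be the model of $Y_1(\nu)$ that classifies embeddings $\mu_\nu\hookrightarrow E$. The $q$-expansion principle, applied to $t^{\pm1}$ and $\Theta^{\pm1}$, gives $t$ and $\Omega$. The field $\partial$ is dual to $\Omega$ under the Kodaira–Spencer isomorphism.

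**(F3)** These formulas continue analytically. Each $\tau$ with $t(\tau)\neq\infty$ (together with a branch of $\sqrt{E_4}$ if $s=1/6$) gives a point of $Y(\mathbb C)$ with fibre $\mathbb C/(\mathbb Z+e\tau\mathbb Z)$. Every point arises in this way, and $t:Y(\mathbb C)\to\mathbb C^\times$ is onto.

The function $w=\partial t/t$ is regular on $Y$. We have $\partial=w\theta$ and $\partial w=tR'(t)/2$. In every case $R$ is separable modulo $p$. Hence at each point in characteristic $p$ there is an étale coordinate: we use $t$ where $w\ne0$, and $w$ where $w=0$.

### Truncated sums as linear functionals

Let $H=H^1_{\rm dR}(E/Y)$, with Gauss–Manin connection $\nabla$ and cup product $\langle\,,\rangle$. Put
$$M=\mathrm{Sym}^2H,\qquad\Omega_i=\nabla_\partial^{\,i}\Omega.$$
On the Tate curve, $\omega'=\nabla_{\theta_q}\omega_{\rm can}$ is horizontal and $\langle\omega_{\rm can},\omega'\rangle=\pm e$ [K, Appendix 1]. In the basis $\omega_{\rm can}^2,\ \omega_{\rm can}\omega',\ \omega'^2$, the matrix of $\Omega_0,\Omega_1,\Omega_2$ is triangular with diagonal $\Theta,\,2,\,2\Theta^{-1}$. Their determinant, measured by the cup product, is therefore the unit $\pm4e^3$. So they form a basis of $M$ over all of $Y$.

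The operators $wL$ and $\Theta^{-2}\theta_q^3\Theta^{-1}$ are monic of order three in $\partial$ and have the same solutions. Hence they are equal. The second one kills $\Omega$. So $wL$ is the relation expressing $\Omega_3$ in the basis $\Omega_0,\Omega_1,\Omega_2$.

Define an $\mathcal O_Y$-linear map
$$\lambda_N:M\to\mathcal O_Y,\qquad\lambda_N(\Omega_i)=\partial^iF_N(t)\quad(i=0,1,2).$$
Its covariant derivative is the $\mathcal O_Y$-linear map $\lambda_N'(\xi)=\partial(\lambda_N\xi)-\lambda_N(\nabla_\partial\xi)$. By (4),
$$\lambda_N'(\Omega_0)=\lambda_N'(\Omega_1)=0,\qquad\lambda_N'(\Omega_2)=wLF_N\in m_Nw\,\mathcal O_Y.\tag{5}$$

Let $P\in Y(\bar{\mathbb Q})$, $t_0=t(P)$ and $w_0=w(P)\ne0$. For $(a,b)\ne(0,0)$ put
$$\xi=a\,\Omega_0(P)+\frac b{w_0}\,\Omega_1(P),\qquad\text{so that}\quad\lambda_N(\xi)=S_N.\tag{6}$$

**Lemma 1.** *Let $\omega$ be a nonzero holomorphic differential on $E_P$. Then $\xi=\omega\eta$ with $0\ne\eta\in H_P$ and $\langle\omega,\eta\rangle=\pm2e\,b/w_0$. If $P$ comes from $\tau_0$, then (1) holds if and only if $\eta\in H^{0,1}(E_P)$.*

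*Proof.* The assertions do not depend on the scaling of $\omega$, so take $\omega=\omega_{\rm can}=2\pi i\,dz$. Then $\xi=\omega\eta$ with
$$\eta=a\Theta\omega+b\,\frac t{t'}\big(\Theta'\omega+2\Theta\nabla_{d/d\tau}\omega\big).$$
The value of the pairing follows from $t'=2\pi i\,wt\Theta$. Comparing periods gives $\nabla_{d/d\tau}\,dz=(dz-d\bar z)/(\tau-\bar\tau)$. So the $(1,0)$-part of $\eta$ is $\Theta\omega$ times the left side of (1). ∎

Thus $(t_0,a,b)$ is a Ramanujan triple exactly when, for some $P$ above $t_0$, the curve $E_P$ has CM and $\omega,\eta$ span its two CM eigenlines.

## 3. A congruence of power series

Let $B=\mathbb Z_p[[q]]=\mathbb Z_p[[t]]$, and let $\phi$ be the substitution $q\mapsto q^p$.

**Proposition 2.** *For every $N\ge1$,*
$$F_{pN}\equiv\frac F{\phi F}\,\phi(F_N)\pmod{p^3m_NB}.$$

The case $N=1$, modulo $p^3$, is due to Beukers [B].

### Proof in the hypergeometric cases

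We construct a $p$-adic telescoping certificate, in the spirit of Dwork's theory. Put
$$Q(X)=(2X+1)(\alpha X^2+\alpha X+\beta),\qquad r_k(X)=\prod_{j=0}^{k-1}\frac{Q(X+j)}{(X+j+1)^3},$$
so that $u_{n+k}=u_nr_k(n)$. Write $B\langle X\rangle$ for the $p$-adic completion of $B[X]$, and similarly $\mathbb Z_p\langle X\rangle$.

*Step 1: interpolating $u_{pn}/u_n$.* On $p\mathbb Z_p$, Morita's gamma function satisfies
$$\log\Gamma_p(x)=l_1x+\sum_{k\ge3\text{ odd}}\frac{l_k\,x^k}{k(k-1)},$$
where $pl_k\in\mathbb Z_p$ for $k\ge3$, and $l_3\in\mathbb Z_p$ because $p\ge5$ [R, Ch. 7, §1]. Hence $\log\Gamma_p(pX)\in l_1pX+p^3X^3\mathbb Z_p\langle X\rangle$.

We have $\Gamma_p(pn)=(-1)^n(pn)!/(p^nn!)\equiv1\pmod p$. Also $u_n=\prod_j(jn)!^{c_j}$ with $\sum jc_j=0$. The linear terms therefore cancel in $G(X)=\prod_j\Gamma_p(pjX)^{c_j}$, and
$$G\in1+p^3X^3\mathbb Z_p\langle X\rangle,\qquad u_{pn}=G(n)u_n.$$
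Moreover,
$$G(X+n)\,r_n(X)=G(X)\,r_{pn}(pX).\tag{7}$$
Indeed, (7) holds at all positive integers $X$, and a nonzero element of $\mathbb Z_p\langle X\rangle$ has finitely many zeros in $\mathbb Z_p$.

*Step 2: summing in blocks of length $p$.* Put $\tilde t=\phi(t)$ and $\rho=t^p/\tilde t\in1+ptB$. Define
$$U(X)=G(X)\,\rho^X\sum_{k=0}^{p-1}r_k(pX)\,t^k\in B\langle X\rangle.$$
Then
$$u_n\tilde t^{\,n}U(n)=\sum_{k=0}^{p-1}u_{pn+k}t^{pn+k}.$$
For $k<p$, the function $r_k(pX)$ is an integral power series in $pX$. The coefficient of $X^j$ in $\rho^X$ is divisible by $p^j/j!$, hence by $p^3$ when $j\ge3$. So **$U$ has degree at most 2 modulo $p^3$.**

*Step 3: telescoping.* Put $\delta h=\tilde t\,Q(X)h(X+1)-X^3h(X)$. The polynomial $\delta X^j$ has degree $j+3$ and leading coefficient $2\alpha\tilde t-1\in B^\times$. So $1,X,X^2,\delta1,\delta X,\dots$ is a basis of $B[X]$. Completing and using Step 2, we obtain
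$$U=\Phi_0+\Phi_1X+\Phi_2X^2+\delta h,\qquad\Phi_j\in B,\quad h\in p^3B\langle X\rangle.\tag{8}$$
The quantity $u_n\tilde t^{\,n}(\delta h)(n)$ is the forward difference of $n^3u_n\tilde t^{\,n}h(n)$. Summing over $n<N$ gives
$$F_{pN}=\sum_{j=0}^2\Phi_j\,\phi(\theta^jF_N)+N^3u_N\tilde t^{\,N}h(N).\tag{9}$$

*Step 4: identifying the $\Phi_j$.* Let $\varepsilon$ be a variable with $\varepsilon^3=0$. The series $\sum_nr_n(\varepsilon)t^{n+\varepsilon}$ and $Fq^\varepsilon$ are both killed by $L$, and both have the form $t^\varepsilon(1+O(t))$. So they are equal.

Put $X=n+\varepsilon$ in (8), multiply by $r_n(\varepsilon)\tilde t^{\,n+\varepsilon}$, and sum $t$-adically over $n\ge0$. The $\delta h$ term telescopes to a multiple of $\varepsilon^3=0$. By (7) and $G(\varepsilon)=1$, the left side becomes $\sum_nr_n(p\varepsilon)t^{n+p\varepsilon}$. Therefore
$$Fq^{p\varepsilon}=\sum_{j=0}^2\Phi_j\,\phi\big(\theta^j(Fq^\varepsilon)\big).$$
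Now $\theta^j(Fq^\varepsilon)$ is $q^\varepsilon$ times a polynomial in $\varepsilon$ of exact degree $j$. Comparing powers of $\varepsilon$ gives $\Phi_2=\Phi_1=0$ and $\Phi_0=F/\phi F$. The proposition follows from (9). ∎

### Proof in the sporadic cases

The group $\Gamma$ has two cusps. The Hauptmodul $t$ vanishes at $\infty$ and has its pole at the other cusp $\mathfrak c$. The form $\Theta$ vanishes only at $\mathfrak c$, where $t\Theta$ is finite and nonzero. Its character $\chi$ on $\Gamma_0(\nu)$ is $(\frac\cdot5)$ for $\nu=5$ and is trivial otherwise.

It follows that
$$\mathcal M_n=\{f(t)/\Theta:\ f\in\mathbb C[t],\ \deg f<n\}$$
is the space of weakly holomorphic forms of weight $-2$, with the multiplier of $1/\Theta$, that are bounded at $\infty$ and are $O(|t|^n)$ at $\mathfrak c$.

Let $U_p\sum c_nq^n=\sum c_{pn}q^n$. In weight $-2$, the operator $\phi+\chi(p)p^3U_p$ is a multiple of the Hecke operator $T_p$. We claim that it maps $\mathcal M_n$ into $\mathcal M_{pn}$.

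It preserves the multiplier, since $T_p$ commutes with Atkin–Lehner involutions when $\chi$ is trivial. The matrices defining $T_p$ change the denominator of a cusp only by a power of $p$, so they preserve its gcd with $\nu$. That gcd determines the width of the cusp and the order of $t$ there. These matrices multiply exponential growth rates by at most $p$. This proves the claim.

Put $g_N=F_N/F$. It lies in $\mathcal M_N$ and in $1+q^N\mathbb Z[[q]]$. Set $g_{N/p}=0$ if $p\nmid N$. We prove $g_{pN}\equiv\phi g_N\pmod{(pN)^3B}$ by induction on $N$.

First, $U_pg_N\equiv g_{N/p}\pmod{N^3B}$. This is vacuous if $p\nmid N$. If $p\mid N$, it follows by applying $U_p$ to the induction hypothesis for $N/p$. Hence
$$g=\phi g_N+\chi(p)p^3\,(U_pg_N-g_{N/p})$$
lies in $\mathcal M_{pN}$ and satisfies $g\equiv\phi g_N\pmod{(pN)^3B}$.

So $Fg$ is a polynomial in $t$ of degree less than $pN$, and it is congruent to $F\phi g_N=F+O(t^{pN})$. It is therefore congruent to $F_{pN}$. Thus $g_{pN}\equiv g\equiv\phi g_N$. ∎

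## 4. Proof of Theorem A

Let $W=W(\bar{\mathbb F}_p)$ and $\mathcal O=W[\sqrt p]$. Let $A$ and $\hat B$ be the $p$-adic completions of $\mathcal O(Y)$ and $\mathbb Z_p((q))$. We use the three pairs
$$(\Lambda,I)=(A,pA),\qquad(\hat B,p\hat B),\qquad(\mathcal O,\sqrt p\,\mathcal O).$$
Each ideal has divided powers, because $p\ge5$. The rings $\hat B$ and $\mathcal O$ are discrete valuation rings, and we normalize $v(p)=1$.

We recall the standard functoriality of crystalline cohomology [BO]. Let $E_1,E_2$ be elliptic curves over $\Lambda$. A homomorphism $f$ from $E_2\bmod I$ to $E_1\bmod I$ induces a map
$$f^*:H^1_{\rm dR}(E_1/\Lambda)\to H^1_{\rm dR}(E_2/\Lambda).$$
This map is compatible with composition and base change. It is the usual pull-back when $f$ lifts, and it multiplies the cup product by $\deg f$. We need two instances, and we use the same letters for their symmetric squares.

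- **Parallel transport.** Let $P_1\equiv P_2\pmod I$ in $Y(\Lambda)$. Let $z$ be an étale coordinate there, and put $\Delta=z(P_2)-z(P_1)$. The identity modulo $I$ induces
$$\Pi:H_{P_2}\to H_{P_1},\qquad \zeta(P_2)\mapsto\sum_{k\ge0}\frac{\Delta^k}{k!}\,(\nabla_{d/dz}^k\zeta)(P_1).$$
- **Verschiebung.** Suppose that $P'\bmod I$ is the Frobenius twist of $P\bmod I$. The Verschiebung $\bar E_P^{(p)}\to\bar E_P$ induces $V_{P,P'}:H_P\to H_{P'}$. For two choices $P_1,P_2$ of $P'$ we have $V_{P,P_1}=\Pi\,V_{P,P_2}$.

### Moving the base point

**Lemma 3.** *Let $\Lambda$ be $\hat B$ or $\mathcal O$, and let $P_1,P_2,\Delta$ be as above. For $i=0,1$ put*
$$\mathcal E_i=\lambda_N(\Omega_i(P_2))-\lambda_N(\Pi\,\Omega_i(P_2)).$$

*(a) If $v(\Delta)\ge1$, then $v(\mathcal E_i)\ge v(m_N)+3-i$.*

*(b) If $v(\Delta)\ge\frac12$ and $v(w(P_1))>0$, then $v(\mathcal E_i)>v(m_N)+1$.*

*Proof.* Taylor's formula gives $\mathcal E_i=\sum_k d_k(P_1)\Delta^k/k!$, where
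$$d_k=(d/dz)^k\lambda_N(\Omega_i)-\lambda_N(\nabla_{d/dz}^k\Omega_i).$$
We have $d_0=0$ and
$$d_{k+1}=\frac{d}{dz}d_k+(\partial z)^{-1}\lambda_N'(\nabla_{d/dz}^k\Omega_i).$$
By (5), every $d_k$ is divisible by $m_N$. Moreover $d_k=0$ for $k<3-i$, and $d_{3-i}$ is divisible by $m_Nw$.

Part (a) follows from $v(p^k/k!)\ge\min(k,3)$. In (b), the terms with $k\ge3$ satisfy $v(\Delta^k/k!)\ge k/2-v(k!)\ge3/2$. The term $k=2$ occurs only for $i=1$, and it is divisible by $m_Nw(P_1)\Delta^2$. ∎

### A congruence valid on the whole curve

Since $Y$ is smooth and affine, there is a lift of Frobenius $\psi:A\to A$. For a point $P:A\to\Lambda$, write $P\psi$ for the composite.

**Proposition 4.** *For every $P\in Y(\mathcal O)$ and $i=0,1$,*
$$\lambda_{pN}(\Omega_i(P))\equiv\lambda_N\big(V_{P,P\psi}\,\Omega_i(P)\big)\pmod{p^3m_N}.$$

*Proof.* By base change it suffices to treat the universal point, where both sides lie in $A$. The $q$-expansion map $A\to\hat B$ is injective modulo $p$, because $Y_{\mathbb F_p}$ is an integral curve and $t(q)$ is nonconstant. So it detects divisibility by powers of $p$. We may therefore take $P$ to be the $q$-expansion point.

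Put $P_1=P\psi$ and $P_2=\phi P$. The Verschiebung lifts to the isogeny $\mathbb G_m/q^{pe\mathbb Z}\to\mathbb G_m/q^{e\mathbb Z}$ induced by the identity of $\mathbb G_m$. This isogeny preserves $\omega_{\rm can}$ and commutes with $\nabla$. Put $\Phi=F/\phi F$. Since $\partial\circ\phi=p\,\Phi^{-1}\phi\circ\partial$, we get
$$V_{P,P_2}\Omega_0=\Phi\,\Omega_0(P_2),\qquad V_{P,P_2}\Omega_1=(\partial\Phi)\,\Omega_0(P_2)+p\,\Omega_1(P_2).\tag{10}$$
Proposition 2 and its derivative say that, modulo $p^3m_N$,
$$F_{pN}\equiv\Phi\,\phi(F_N),\qquad\partial F_{pN}\equiv(\partial\Phi)\,\phi(F_N)+p\,\phi(\partial F_N).$$
This is the assertion with $P_2$ in place of $P_1$. By (10) and Lemma 3(a), replacing $P_2$ by $P_1$ changes the right side by a multiple of $p^3m_N$. ∎

### Specializing to the CM point

Let $P$ be the CM point of the triple, and let $\xi=\omega\eta$ be as in (6) and Lemma 1.

*The point $P$ is defined over $\mathcal O$.* First, $P$ is $p$-integral. In the hypergeometric cases this holds because $x(1-x)$ is a unit. In the sporadic cases it holds because $j(E_P)$ is integral and $Y$ is finite over the $j$-line. Next, $t_0\in W$ and $w_0=\sqrt{R(t_0)}\in\mathcal O$. One of $t,w$ is an étale coordinate at the reduction of $P$, so Hensel's lemma gives $P\in Y(\mathcal O)$.

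Since $\sqrt{-D}\in\mathcal O$, all endomorphisms of $E_P$ are defined over $\mathcal O$. By hypothesis, the coefficients $a$ and $b/w_0$ of $\xi$ lie in $\mathcal O$.

*The class $\xi$ is an eigenvector.* Put $P_2=\sigma P$ and $V=V_{P,P_2}$. Choose $\iota\in\mathrm{End}(E_P)$ with $\iota^*\omega=\mu\omega$, where $\mu$ is a nonzero rational multiple of $\sqrt{-D}$. By Lemma 1, $\iota^*\eta=-\mu\eta$.

The conjugate $\iota^\sigma$ reduces to the Frobenius twist of $\iota$. Naturality of the Verschiebung gives
$$V\iota^*=(\iota^\sigma)^*V.$$
The eigenvalues of $(\iota^\sigma)^*$ on $\omega^\sigma$ and $\eta^\sigma$ are $\sigma\mu$ and $-\sigma\mu$. Hence $V$ maps the lines of $\omega,\eta$ to those of $\omega^\sigma,\eta^\sigma$. It keeps their order if $\sigma\mu=\mu$, and reverses it if $\sigma\mu=-\mu$.

In both cases $V\xi=\vartheta\,\xi^\sigma$ for a scalar $\vartheta$. Since the cup product is alternating,
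$$p\langle\omega,\eta\rangle=\langle V\omega,V\eta\rangle=\frac{\mu}{\sigma\mu}\,\vartheta\,\sigma\langle\omega,\eta\rangle.$$
By Lemma 1, $\langle\omega,\eta\rangle/\mu$ is a nonzero rational multiple of $\kappa$. Therefore
$$V\xi=p\,\epsilon\,\xi^\sigma,\qquad\epsilon=\kappa/\sigma(\kappa).\tag{11}$$
The number $\epsilon$ is a unit whose square lies in $W$, so $\epsilon\in W$.

*Conclusion.* Put $P_1=P\psi$. By (6), Proposition 4 and (11),
$$S_{pN}\equiv\lambda_N(\Pi V\xi)=p\epsilon\,\lambda_N(\Pi\xi^\sigma)\pmod{p^3m_N}.$$
Also $\lambda_N(\xi^\sigma)=\sigma(S_N)$.

If $w_0$ is a unit, use the coordinate $t$. Both $t(P_1)$ and $t(P_2)$ are congruent to $t_0^p$ modulo $p$, so Lemma 3(a) applies. If $w_0$ is not a unit, Lemma 3(b) applies. In either case
$$v\big(\lambda_N(\Pi\xi^\sigma)-\sigma(S_N)\big)>v(m_N)+1.$$
Thus $S_{pN}-p\epsilon\,\sigma(S_N)$ has valuation greater than $v(m_N)+2$. It lies in $W$, so its valuation is at least $v(m_N)+3$. This proves Theorem A. ∎

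## 5. Proof of Theorem B

For an elliptic curve $\bar E$ over a finite field, let $V:H^1_{\rm dR}(\bar E)\to H^1_{\rm dR}(\bar E^{(p)})$ be pull-back by the Verschiebung. We use three standard facts [O]:

- The image of $V$ is the line of holomorphic differentials.
- The kernel of $V$ is the image of pull-back by Frobenius.
- $V$ is nonzero on holomorphic differentials exactly when $\bar E$ is ordinary.

The first lemma is a form of a theorem of Serre. We include a proof because primes of every residue degree must be counted.

**Lemma 5.** *Let $E$ be an elliptic curve without CM over a Galois number field $K$. The rational primes $p$ such that $E$ is supersingular at some $\mathfrak p\mid p$ have natural density zero.*

*Proof.* Let $\varrho:G_K\to\mathrm{PGL}_2(\mathbb Q_2)$ be the projective 2-adic representation. Its image is open [Se]. Let $\mathcal G$ be the quotient of $G_{\mathbb Q}$ by the intersection of the finitely many conjugates of $\ker\varrho$. This is a compact 2-adic Lie group.

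Its Lie algebra is a subdirect product of copies of $\mathfrak{sl}_2$. Hence it is a direct sum of ideals isomorphic to $\mathfrak{sl}_2$. The map $d\varrho$ is injective on one of them, $\mathfrak g_1$, and kills the others.

The twelfth power of a supersingular Frobenius endomorphism is an integer. Put $n=12[K:\mathbb Q]$. Apart from finitely many, the primes in question therefore have a Frobenius element in the closed analytic set
$$Z=\{g\in\mathcal G:\varrho(g^n)=1\}.$$

We show that $Z$ has empty interior. Let $g\in Z$, and let $r\ge1$ be minimal with $\mathrm{Ad}(g^r)\mathfrak g_1=\mathfrak g_1$. Every automorphism of $\mathfrak{sl}_2$ fixes a nonzero vector, so $\mathrm{Ad}(g^r)$ fixes some $0\ne X_1\in\mathfrak g_1$. Then $X=\sum_{i<r}\mathrm{Ad}(g^i)X_1$ is fixed by $\mathrm{Ad}(g)$, and $d\varrho(X)\ne0$. For small $y\ne0$,
$$\varrho\big((g\exp yX)^n\big)=\exp(ny\,d\varrho(X))\ne1.$$

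An analytic set with empty interior has Haar measure zero. The set $Z$ has finitely many conjugates, so Chebotarev's theorem finishes the proof. ∎

The next lemma is a density-one variant of the algebraicity theorems of the Chudnovskys and Bost [Ch, Bo]. The proof follows the Chudnovskys' method.

**Lemma 6.** *Let $E$ be an elliptic curve over a number field $K$, and let $\eta\in H^1_{\rm dR}(E/K)$. Suppose that $V\eta=0$ modulo every $\mathfrak p\mid p$, for all $p$ outside a set $\Sigma$ of natural density zero. Then $\eta=0$.*

*Proof.* Suppose $\eta\ne0$. Choose a short Weierstrass equation over $\mathcal O_K$. After scaling, $\eta=(k_0+k_1x)\,dx/2y$ with $k_0,k_1\in\mathcal O_K$. Enlarge $\Sigma$ by a finite set containing the bad and the ramified primes. In the parameter $T=-x/y$,
$$\eta=\sum_{n\ge-1}c_nT^{n-1}\,dT,\qquad c_n\in\mathcal O_K,\quad c_0=0.$$

*Denominators.* Pull-back by Frobenius kills 1-forms, so classes in its image vanish on the affine curve $\bar E\setminus\{O\}$. Hence, for $p\notin\Sigma$, the form $\eta$ is exact modulo each $\mathfrak p\mid p$. So $p\mid c_n$ whenever $p\mid n$. Put
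$$f=T\int\eta=\sum_{n\ne0}\frac{c_n}n\,T^{n+1}\in K[[T]].$$
The coefficients of $f$ up to $T^n$ have the common denominator
$$D_n=\prod_{p\le\sqrt n}p^{\lfloor\log n/\log p\rfloor}\prod_{p\in\Sigma,\ p\le n}p,\qquad\text{and}\quad\log D_n=o(n).$$
All conjugates of $f$ have positive radius of convergence. Since $\eta$ has a nonzero period, $f$ is transcendental over $\mathbb C(T)$.

*Auxiliary function.* Fix an integer $J$, and take $J'\ge J$ large in terms of $J$. Put $n_0=\lfloor JJ'/(2[K:\mathbb Q])\rfloor$. We may assume $D_n^J\le \exp(n)$ for all $n\ge n_0$. The constants $C_i$ below are independent of $J$ and $J'$.

Siegel's lemma gives rational integers $a_{ij}$, not all zero, with $|a_{ij}|\le \exp(C_1n_0)$, such that
$$\mathcal F=\sum_{i<J',\ j<J}a_{ij}T^if^j=O(T^{n_0}).$$
Since $f$ is transcendental, $\mathcal F\ne0$. Let $\ell T^n$ be its leading term, so that $n\ge n_0$. Then $D_n^J\ell$ is a nonzero algebraic integer whose conjugates have absolute value at most $\exp(C_2n)$. Taking the norm gives
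$$|\ell|\ge \exp(-C_3n).$$

*Upper bound.* Use the uniformizing variable $u=\int dx/2y=T+\cdots$. The function $T$ is elliptic in $u$, and $f/T$ is a linear combination of $1$, $u$ and the Weierstrass function $\zeta(u)$. Let $\Psi$ be $\wp'$ times the cube of the Weierstrass sigma function, scaled so that $\Psi(0)=1$. Then $\Psi$, $\Psi T$ and $\Psi f$ are entire, and they are bounded by $\exp(C_4(1+|u|^2))$.

The entire function $\Psi^{J+J'}\mathcal F$ has leading term $\ell u^n$. Cauchy's inequality on $|u|=\sqrt J$ gives
$$|\ell|\,J^{n/2}\le JJ'\exp\big(C_1n_0+C_4(1+J)(J+J')\big)\le \exp(C_5n).$$
So $\sqrt J\le \exp(C_3+C_5)$, which is false for large $J$. ∎

**Proof of Theorem B.** Choose $P\in Y(\bar{\mathbb Q})$ above $t_0$. Enlarge $K$ so that it is Galois over $\mathbb Q$ and so that $P$ and all endomorphisms of $E_P$ are defined over it. This preserves the hypothesis. Write $\xi=\omega\eta$ over $K$ as in Lemma 1, so that $\eta\ne0$.

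Discard finitely many primes. Modulo $\mathfrak p$ we can then write
$$V\omega=h\,\omega^{(p)},\qquad V\eta=h'\,\omega^{(p)}.$$
Since $\lambda_1(\Omega)=1$, the value $\lambda_1\big((\omega^{(p)})^2\big)$ is nonzero. By Proposition 4 with $N=1$, the sum $S_p$ is congruent to a unit times $hh'$. Hence, for $p$ outside a set of density zero,
$$V\eta=0\quad\text{modulo every ordinary prime }\mathfrak p\mid p.\tag{12}$$
If $E_P$ had no CM, Lemmas 5 and 6 would give $\eta=0$. So $E_P$ has CM.

Take $\iota$ and $\mu$ as in §4. Write $\eta=k\omega+\eta_0$ with $k\in K$ and $\iota^*\eta_0=-\mu\eta_0$. Let $p$ be a large prime that splits in the CM field. Then $E_P$ is ordinary at $\mathfrak p\mid p$, and $\mu^p\equiv\mu$.

The twisted endomorphism $\iota^{(p)}$ acts by $\mu$ on $\omega^{(p)}$ and by $-\mu$ on $V\eta_0$. As $V\eta_0$ is a multiple of $\omega^{(p)}$, it must vanish. So (12) gives $k\equiv0$ modulo infinitely many primes, and $k=0$.

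Thus $\omega$ and $\eta$ span the two CM eigenlines. By Lemma 1, $b\ne0$ and (1) holds. ∎
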